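\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,times,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{observation}[theorem]{Observation}
\DeclareMathOperator{\spn}{span}
\DeclareMathOperator{\leak}{leak}
\DeclareMathOperator{\KL}{KL}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cL}{\mathcal{L}}

\title{Prophet Inequalities for Matroid Intersections\\ Beyond the Linear Barrier}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study how the competitive ratio of prophet inequalities grows with the number $q$ of matroid constraints. The known guarantees, including those based on online contention resolution schemes, are linear in $q$. We show that the answer depends on the adversary.

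When the arrival order is fixed in advance, but unknown to the algorithm, we obtain a ratio of $O(q\log\log q/\log q)$ for any $q$ matroids representable over a common field. The same bound holds for linear matroid parity constraints, and for arbitrary matroids on at most $2^{O(q)}$ elements. It matches a recent lower bound up to the $\log\log q$ factor. Our algorithm does not round a relaxation. It simulates a random feasible set built from the prophet's solution, and the analysis rests on an entropic form of Lov\'asz's two families theorem.

Against the almighty adversary, in contrast, every online algorithm loses a factor of $\Omega(q/\log^* q)$. Hence, online contention resolution is optimal up to an iterated logarithm in the model for which it was designed, and the two adversaries are asymptotically different.
\end{abstract}

\section{Introduction}

A prophet inequality compares an online algorithm, which sees independent random values one at a time and must accept or reject each on the spot, with a prophet who sees all values before choosing. Such inequalities underlie much of the theory of posted pricing~\cite{CHMS}. Under a single matroid constraint the optimal competitive ratio is $2$~\cite{KW}, and this remains true against the strongest adversary~\cite{ABHM}.

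Allocation problems often involve several constraints at once, and a basic question is how the ratio grows for the intersection of $q$ matroids. Kleinberg and Weinberg~\cite{KW} proved an upper bound of $4q-2$. Feldman, Svensson and Zenklusen~\cite{FSZ} introduced online contention resolution schemes (OCRSs) and used them to obtain $e(q+1)$. The best published bound is $q+1$, due to Correa et al.~\cite{CCFPW} for partition matroids and to MacRury, Nuti and Vondr\'ak~\cite{MNV} in general. The lower bound was raised from $\Omega(\sqrt q)$~\cite{KW} to $q^{1/2+\Omega(1/\log\log q)}$ by Saxena, Velusamy and Weinberg~\cite{SVW}, who asked whether asymptotically better algorithms exist. Recently, Fotakis, Platanos and Tolias~\cite{FPT} raised it to $\Omega(q/\log q)$.

Contention resolution cannot give a sublinear ratio. It compares the algorithm with the natural linear relaxation, whose integrality gap is at least $q-1$ for infinitely many $q$~\cite{CL}. In this paper we work with the prophet's integral solution instead. The algorithm imitates a random feasible set, which we call a \emph{virtual solution}, and its loss is governed by how much the parts of this set reveal about each other.

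The standard hard instance~\cite{BIK,KW} shows why information is the right quantity. There are many groups of $p$ elements, each element has value $1$ with probability $1/p$ and value $0$ otherwise, and a feasible set must lie within one group. With $p^p$ groups the prophet usually finds a group in which all values are $1$. An online algorithm gets $O(1)$, because its first pick commits it to a group, a choice worth $p\log p$ bits. However, by the two families theorem of Bollob\'as~\cite{Bol}, $q$ partition matroids can express at most $4^q$ such groups. A pick therefore commits the algorithm to only $O(q)$ bits, which forces $p=O(q/\log q)$ (see~\cite{AA,SVW,FPT}). We turn this limitation of one instance into an algorithm for all instances with linear matroids.

We define virtual solutions in Section~\ref{sec:def}, state our results in Section~\ref{sec:results}, and describe their consequences for pricing in Section~\ref{sec:apps}.

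\subsection{Virtual solutions}\label{sec:def}

There is a set $N$ of $n$ agents with independent values $Z_i\ge0$ of known distributions and finite means. An algorithm is \emph{$\alpha$-competitive} if the expected value of the feasible set it selects is at least $1/\alpha$ times the expected maximum value of a feasible set. We consider two adversaries from~\cite{FSZ}. The \emph{offline adversary} fixes the order of the agents in advance, and the algorithm learns it only as they arrive. The \emph{almighty adversary} chooses the order after seeing all values and all random bits of the algorithm.

\begin{definition}[parity constraint]
A \emph{$q$-parity constraint} is given by a matroid $M$, whose elements we call \emph{points}, and disjoint non-empty sets $Q_i$ of at most $q$ points, one for each agent. A set $I\subseteq N$ is feasible if $\bigcup_{i\in I}Q_i$ is independent. The constraint is \emph{linear} if $M$ is representable over some field.
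\end{definition}

Taking $M$ to be a direct sum shows that intersections of $q$ matroids, $q$-matchoids and matchings in hypergraphs of rank $q$ are all $q$-parity constraints. They are linear if the matroids are representable over a common field. This covers any combination of graphic, cographic, regular, laminar and transversal matroids and gammoids. We assume that every single agent is feasible.

It is convenient to first treat values that are powers of an integer $\Gamma\ge2$. A \emph{$\Gamma$-graded instance} has \emph{elements} $E=N\times\{1,\dots,m\}$. The elements $(i,\ell)$ form \emph{level} $\ell$ and have weight $w_\ell=w_1\Gamma^{\ell-1}$. Independently of the other agents, each agent has at most one \emph{active} element. We denote the set of active elements by $R$, and let $\rho_e=\Pr[e\in R]$. The element $(i,\ell)$ owns a private parallel copy of $Q_i$, and a set of elements is feasible if its points are independent. In particular, a feasible set contains at most one element of each agent.

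\begin{definition}[virtual solution]
A \emph{virtual solution} is a finite family of jointly distributed pairs of random sets $A_\lambda\subseteq T_\lambda$, called \emph{parts}, together with numbers $\beta_\lambda>0$ and $\sigma_\lambda>1$, such that:
\begin{enumerate}
\item[(i)] The sets $A_\lambda$ are disjoint, and their union $A$ is feasible.
\item[(ii)] Each $T_\lambda$ lies in a fixed level $\ell(\lambda)$, and within each level the numbers $\beta_\lambda$ sum to at most $1$.
\item[(iii)] $\Pr[e\in A_\lambda\mid T_\lambda\setminus\{e\}]\le\beta_\lambda\exp(-\sigma_\lambda)\rho_e$ for every $\lambda$ and $e$.
\end{enumerate}
\end{definition}

Condition (iii) says that a part, taken by itself, asks for $e$ much less often than $e$ is active. Knowing the other parts may use up this slack. We measure this by mutual information $I(\cdot\,;\cdot)$, always in nats.

\begin{definition}[leakage and guarantee]
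The \emph{leakage} of a part is $\leak_\lambda=I(T_\lambda;A\setminus A_\lambda)+\E|T_\lambda|$. The \emph{guarantee} of a virtual solution is
\[
\E[w(A)]-\sum_\lambda w_{\ell(\lambda)}\cdot\frac{\leak_\lambda}{\sigma_\lambda-1}\enspace.
\]
\end{definition}

\subsection{Our results}\label{sec:results}

Our main result is a sublinear prophet inequality. Asymptotic statements refer to large $q$, and their constants do not depend on $n$, the rank or the field.

\begin{theorem}\label{thm:main}
Every linear $q$-parity constraint admits an $O(q\log\log q/\log q)$-competitive algorithm against the offline adversary. In particular, this holds for the intersection of any $q$ matroids representable over a common field. If all non-zero values lie within a constant factor of each other, the ratio is $O(q/\log q)$.
\end{theorem}

The $\Omega(q/\log q)$ lower bound of~\cite{FPT} uses partition matroids and a known order. Thus, Theorem~\ref{thm:main} determines the optimal ratio for linear matroids up to a factor of $O(\log\log q)$. Representability is needed only for very large instances.

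\begin{theorem}\label{thm:general}
Every $q$-parity constraint on $n$ agents, over an arbitrary matroid, admits an $O(p\log\log p/\log p)$-competitive algorithm against the offline adversary, where $p=q+\ln n$.
\end{theorem}

The $e(q+1)$ guarantee of~\cite{FSZ} holds against the almighty adversary. We show that in this model it is almost best possible, even for adaptive algorithms. Let $p_0=1$ and $p_{k+1}=\exp(p_k)$, and let $\log^*q$ be the least $k$ with $p_k\ge q$.

\begin{theorem}\label{thm:almighty}
For every $q\ge2$ there is an instance with $q$ partition matroids on which no online algorithm is better than $q/(22\log^*q)$-competitive against the almighty adversary.
\end{theorem}

So the optimal ratios against the two adversaries differ by a factor of $(\log q)^{1-o(1)}$, whereas for a single matroid they are equal.

Theorems~\ref{thm:main} and~\ref{thm:general} follow from the next two theorems.

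\begin{theorem}\label{thm:construct}
Consider a $\Gamma$-graded instance with a $q$-parity constraint, where $\Gamma\ge\ln q\ge100$. Let $W$ be the expected weight of the prophet. If the constraint is linear, or if $\ln n\le q$, then there is a virtual solution with guarantee at least $W\ln q/(300000\,q)$.
\end{theorem}

\begin{theorem}\label{thm:simulate}
For every virtual solution there is an online algorithm whose expected weight against the offline adversary is at least the guarantee of that solution.
\end{theorem}

Our results have limits. The factors $\log\log q$ and $\log^*q$ remain, and we do not know whether a sublinear ratio is possible for non-representable matroids on arbitrarily many elements. Our algorithms also do not run in polynomial time. This is unavoidable unless $\mathrm{NP}\subseteq\mathrm{BPP}$, since even offline $q$-dimensional matching is hard to approximate within a factor of $\Omega(q)$~\cite{LST}.

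Several ingredients have earlier sources. Online simulation of a prescribed distribution over feasible sets is also the basis of the stationary OCRSs of Aminian, Niazadeh and Nuti~\cite{ANN}. Bounding the cost of a pick by a log-probability goes back to Rubinstein's algorithm for downward-closed constraints~\cite{Rub}; see~\cite{RS,Zha} for recent work on that problem. The exterior algebra argument in Lemma~\ref{lem:skew} is due to Lov\'asz~\cite{Lov} and Frankl~\cite{Fra}, and is familiar from representative sets~\cite{FLPS}. Lemma~\ref{lem:recouple} is related to the fact that mutual information is at most the logarithm of the rank of the joint distribution matrix (see~\cite{RV}). The chain in Lemma~\ref{lem:chain} is a version of the principal partition, in the spirit of the chain decompositions of~\cite{FSZ,KP}. The instance behind Theorem~\ref{thm:almighty} is a variant of the one in~\cite{FPT}, which builds on~\cite{RS}.

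\subsection{Applications}\label{sec:apps}

Our algorithms can be implemented by take-it-or-leave-it prices that depend on the history.

\begin{corollary}\label{cor:price}
The guarantees of Theorems~\ref{thm:main} and~\ref{thm:general} for social welfare are achieved by sequential posted price mechanisms with randomized adaptive prices, where the seller may break ties at random.
\end{corollary}

A \emph{constrained oblivious posted price mechanism} (COPM)~\cite{CHMS} instead fixes, possibly at random, all prices and a subfamily of the feasible sets. It then serves agents greedily, in an order chosen by an adversary who knows the prices, the subfamily and the values. For $q$ matroids, COPMs within a factor $e(q+1)$ of the optimal revenue were given in~\cite{FSZ}. Little more is possible.

\begin{corollary}\label{cor:copm}
For every $q\ge2$ there is an instance with $q$ partition matroids on which every COPM loses a factor of at least $q/(22\log^*q)$ against the optimal truthful mechanism, in both revenue and welfare.
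\end{corollary}

\section{Constructing Virtual Solutions}

In this section we prove Theorem~\ref{thm:construct}. Section~\ref{sec:sample} sorts the prophet's elements by how hard they are to predict. Section~\ref{sec:low} handles the predictable elements, for any matroid. Section~\ref{sec:decouple} develops the tools for linear matroids, and Section~\ref{sec:high} uses them to handle the remaining elements. Section~\ref{sec:combine} combines the two constructions.

Throughout, $S$ is a maximum weight feasible subset of $R$, so that $W=\E[w(S)]$. Its elements in level $\ell$ form $S_\ell$, and $S_{>\ell}$ and $S_{\ge\ell}$ are defined accordingly. We set
\[
L=300q\qquad\text{and}\qquad t=\frac{\ln q}{15000\,q}\enspace,
\]
and aim for a guarantee of $tW/20$.

For sets $X,Y$ of elements, $r(X)$ is the rank of the points of $X$. We write $r(X\mid Y)=r(X\cup Y)-r(Y)$ and $\kappa(X,Y)=r(X)-r(X\mid Y)$. If $X$ is feasible, then $\kappa(X,Y)$ is the number of its points that the greedy algorithm rejects after $Y$ is contracted. In a linear matroid, $\kappa(X,Y)=\dim(\spn X\cap\spn Y)$. We use two simple observations, along with standard facts collected in Appendix~\ref{app}.

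\begin{observation}\label{obs:thin}
Let $B\subseteq X$ be random feasible sets with $\Pr[e\in B\mid X]\le t$ for all $e$, and let $Y$ be independent of $(B,X)$. Then $\E[\kappa(B,Y)]\le t\cdot\E[\kappa(X,Y)]$. In a linear matroid, $\E[\dim(\spn B\cap V')]\le t\dim V'$ for every fixed subspace $V'$.
\end{observation}
\begin{proof}
Given $X$ and $Y$, fix a maximal set of points of $X$ that is independent after contracting $Y$. It misses $\kappa(X,Y)$ points of $X$, and $\kappa(B,Y)$ is at most the number of missed points that belong to $B$. For the second claim, contract a basis of $V'$ instead of $Y$.
\end{proof}

\begin{observation}\label{obs:mask}
Let $G\subseteq G'$ be random sets, where $G'$ is determined by $Y$. If $A$ is a uniformly random subset of $G$ given $(G,X,Y)$, then $I(X;A\mid Y)\le\E|G'\setminus G|$.
\end{observation}
\begin{proof}
We have $H(A\mid Y)\le\ln2\cdot\E|G'|$ and $H(A\mid X,Y)\ge\ln2\cdot\E|G|$.
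\end{proof}

\subsection{Sampling the prophet's solution}\label{sec:sample}

Let $\theta_0=\sqrt q$, and let $\theta_d=\exp(-2^dL)$ for $d\ge1$. Choose $D\ge1$ so large that $\Pr[e\in S]\ge\theta_{D+1}\rho_e$ whenever $\Pr[e\in S]>0$.

\begin{lemma}\label{lem:sample}
For every level $\ell$ there are random sets $K^d_\ell\subseteq T^d_\ell\subseteq S_\ell$, for $d=0,\dots,D$, such that:
\begin{enumerate}
\item[(a)] $4^d\,\E|T^d_\ell|\le t\,\E|S_\ell|$.
\item[(b)] $\Pr[e\in K^d_\ell\mid T^d_\ell\setminus\{e\}]\le t4^{-d}\theta_d\rho_e$ for every $e$.
\item[(c)] $\sum_d4^d\Pr[e\in K^d_\ell\mid S_\ell]\le t$ for every $e$.
\item[(d)] $\sum_d4^d\,\E|K^d_\ell|\ge t\,\E|S_\ell|/2$.
\end{enumerate}
\end{lemma}
\begin{proof}
We drop the index $\ell$ from the new sets. Let $u_d=t4^{-d}$ and $S^D=S_\ell$. For $d=D,D-1,\dots,0$ do the following.
\begin{itemize}
\item Put each element of $S^d$ into $T^d$ with probability $u_d$, using fresh independent coins.
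\item Let $x^d_e=\Pr[e\in S^d\mid T^d\setminus\{e\}]$, which is a function of $T^d\setminus\{e\}$, and let $C^d=\{e\in S^d: x^d_e<\theta_d\rho_e\}$.
\item Let $K^d=T^d\cap C^d$ and $S^{d-1}=S^d\setminus(C^d\cup T^d)$.
\end{itemize}
Property (a) is clear. The coin of $e$ in round $d$ is independent of $(S_\ell,S^d,T^d\setminus\{e\})$. Hence, the probability in (b) equals $u_dx^d_e\cdot\one[x^d_e<\theta_d\rho_e]$, which proves (b). For the same reason $\Pr[e\in K^d\mid S_\ell]=u_d\Pr[e\in C^d\mid S_\ell]$. This proves (c), as the sets $C^d$ are disjoint. It also reduces (d) to showing $\sum_d\E|C^d|\ge\E|S_\ell|/2$.

Every element of $S_\ell$ lies in some $C^d$, in some $T^d$, or in $S^{-1}$. Since $\sum_{d\ge0}\E|T^d|\le\frac43t\,\E|S_\ell|\le\E|S_\ell|/4$, it remains to prove that $\E|S^{-1}|\le\E|S_\ell|/4$.

Set $T^{-1}=S^{-1}$, $u_{-1}=1$ and $T^{D+1}=\varnothing$. We estimate the joint entropy $H$ of $(T^D,\dots,T^{-1})$ in two ways. These sets are disjoint subsets of $R$, and the elements of one level are active independently. So each outcome has probability at most the product of $\rho_e$ over its elements. With $a^d_e=\Pr[e\in T^d\mid T^{d+1}]$, this gives
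\[
H\ge\sum_{d=-1}^D\sum_e\E\big[a^d_e\ln(1/\rho_e)\big]\enspace.
\]
On the other hand, the binary entropy of $a$ is at most $a(1+\ln(1/a))$, so the chain rule gives
\[
H\le\sum_{d=-1}^D\sum_e\E\big[a^d_e(1+\ln(1/a^d_e))\big]\enspace.
\]

We claim that $a^d_e>0$ implies $a^d_e\ge u_d\theta_{d+1}\rho_e/2$. For $d=D$ this follows from the choice of $D$. For $d<D$, positivity requires that $e\notin T^{d+1}$ and that $x:=x^{d+1}_e\ge\theta_{d+1}\rho_e$. In that case Bayes' rule gives $a^d_e=u_d\cdot x(1-u_{d+1})/(1-u_{d+1}x)\ge u_dx/2$. Subtracting the two estimates now yields
\[
0\le\sum_{d=-1}^D\E|T^d|\cdot\Big(1+\ln\frac2{u_d\theta_{d+1}}\Big)\enspace.
\]
For $d=-1$ the bracket is at most $-0.4\ln q$. For $d\ge0$ it is at most $2+\ln(1/t)+2d+2^{d+1}L\le2.5\cdot2^dL$. Using (a), we obtain
\[
0.4\ln q\cdot\E|S^{-1}|\le5tL\cdot\E|S_\ell|=0.1\ln q\cdot\E|S_\ell|\enspace.\qedhere
\]
\end{proof}

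We split the sampled weight into
\[
W_0=\sum_\ell w_\ell\,\E|K^0_\ell|\qquad\text{and}\qquad W_1=\sum_\ell w_\ell\sum_{d\ge1}4^d\,\E|K^d_\ell|\enspace.
\]
By (c) and (d), we have $tW/2\le W_0+W_1\le tW$.

\subsection{Virtual solutions for arbitrary matroids}\label{sec:low}

\begin{proposition}\label{prop:low}
For every matroid $M$ there is a virtual solution with guarantee at least $0.4W_0-0.05\,tW$.
\end{proposition}

The many elements of a low level may reveal much about the few elements of a high level. We therefore sample the levels independently, and hide the conflicts between them using decoys.

Independently for each level $\ell$, draw a pair $(T_\ell,B_\ell)$ distributed like $(T^0_\ell,K^0_\ell)$. Let $D_\ell$ be the union, over all $j>\ell$, of $B_j$ and of $2\Gamma^{j-\ell-1}-1$ independent copies of $B_j$. We call these copies \emph{decoys}, and we use fresh decoys for every $\ell$. Contract $D_\ell$ and run the greedy algorithm on the points of $B_\ell$ in a fixed order. Let $G_\ell$ be the set of elements all of whose points are accepted, and let $A_\ell$ be a uniformly random subset of $G_\ell$.

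The union $A$ of the sets $A_\ell$ is feasible, because $D_\ell$ contains $A_j$ for every $j>\ell$. We use the parts $A_\ell\subseteq T_\ell$ with $\beta=1$ and $\sigma=\frac14\ln q$. They satisfy (iii) by Lemma~\ref{lem:sample}(b), since $t\sqrt q\le q^{-1/4}$.

Let $h_\ell=\E|B_\ell\setminus G_\ell|$, and note that $h_m=0$. The key point is that these losses are small even when they are weighted by the next level.

\begin{lemma}\label{lem:holes}
$\sum_{\ell<m}w_{\ell+1}h_\ell\le2tq\,W_0$.
\end{lemma}

We first show how the lemma gives the proposition.

\begin{proof}[Proof of Proposition~\ref{prop:low}]
By Lemma~\ref{lem:holes},
\[
\E[w(A)]=\frac12\Big(W_0-\sum_\ell w_\ell h_\ell\Big)\ge\frac12\Big(1-\frac{2tq}\Gamma\Big)W_0\ge0.4W_0\enspace.
\]

Next, we bound the leakage. Write $\mathbf B=(B_1,\dots,B_m)$, and let $\mathbf B_{-j}$ omit $B_j$. For $\ell<j$ let $J_{j\ell}=I(B_j;A_\ell\mid\mathbf B_{-j})$. The set $T_j$ is independent of $\mathbf B_{-j}$, and it affects the other levels only through $B_j$. Given $\mathbf B$, the sets $A_\ell$ are independent, and those with $\ell>j$ do not depend on $B_j$. So Fact~(F2) gives
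\[
I(T_j;A\setminus A_j)\le I(B_j;A\setminus A_j\mid\mathbf B_{-j})\le\sum_{\ell<j}J_{j\ell}\enspace.
\]

Fix $\ell$, and let $C$ be a decoy of level $j$ in $D_\ell$. Swapping $C$ with $B_j$ does not change $D_\ell$. Hence $J_{j\ell}=I(C;A_\ell\mid\mathbf B_{-j})\le I(C;A_\ell\mid\mathbf B)$, where the inequality holds because $C$ is independent of $\mathbf B$. There are at least $\Gamma^{j-\ell-1}=w_j/w_{\ell+1}$ such decoys. Summing over all decoys in $D_\ell$, and using Fact~(F1) and Observation~\ref{obs:mask} with $G'=B_\ell$, we get
\[
\sum_{j>\ell}\frac{w_j}{w_{\ell+1}}J_{j\ell}\le I(\text{decoys in }D_\ell\,;A_\ell\mid\mathbf B)\le h_\ell\enspace.
\]
Lemmata~\ref{lem:holes} and~\ref{lem:sample}(a) now give $\sum_jw_j\leak_j\le2tqW_0+tW\le(2tq+1)tW$. Finally, $(2tq+1)/(\frac14\ln q-1)\le0.05$ because $\ln q\ge100$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:holes}]
Let $S$ be a copy of the prophet's solution that is independent of all the sets $D_\ell$. By Lemma~\ref{lem:sample}(c) and Observation~\ref{obs:thin}, $h_\ell\le\E[\kappa(B_\ell,D_\ell)]\le t\,\E[\kappa(S_\ell,D_\ell)]$. Since $S$ is feasible, $r(S_\ell)=r(S_\ell\mid S_{>\ell})$. Thus, by submodularity,
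\[
\kappa(S_\ell,D_\ell)\le r(S_\ell\mid S_{>\ell})-r(S_\ell\mid D_\ell\cup S_{>\ell})=r(D_\ell\mid S_{>\ell})-r(D_\ell\mid S_{\ge\ell})\enspace.
\]
Let $\gamma_\ell=\E[r(D_\ell\mid S_{\ge\ell})]$, so that $\gamma_m=0$. The set $D_\ell$ is the union of two sets distributed like $B_{\ell+1}$ and $\Gamma$ sets distributed like $D_{\ell+1}$. Hence $\E[r(D_\ell\mid S_{>\ell})]\le2q\,\E|B_{\ell+1}|+\Gamma\gamma_{\ell+1}$, and
\[
w_{\ell+1}\E[\kappa(S_\ell,D_\ell)]\le2q\,w_{\ell+1}\E|B_{\ell+1}|+\Gamma w_{\ell+1}\gamma_{\ell+1}-\Gamma w_\ell\gamma_\ell\enspace.
\]
Summed over $\ell<m$, the last two terms telescope to $-\Gamma w_1\gamma_1\le0$.
\end{proof}

\subsection{Decoupling in linear matroids}\label{sec:decouple}

Assume now that the points are vectors in a finite-dimensional space $V$ over a field $\mathbb F$. By extending the field we may assume that $\mathbb F$ is infinite. A \emph{chain} is a sequence of subspaces $V_1\subseteq\dots\subseteq V_K=V$. All random variables below take finitely many values.

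The next lemma says that two feasible sets can be kept compatible while sharing only about $q$ nats per element. It is the reason for assuming linearity.

\begin{lemma}[decoupling]\label{lem:decouple}
Let $X$ and $Y$ be random variables that determine sets of elements $B_X$ and $B_Y$, which are always disjoint and have a feasible union. Let $a=\E|B_X|$ and $b=\E|B_Y|$, and fix a chain. Then there is a coupling of $X$ and $Y$, with the same marginals, under which:
\begin{itemize}
\item the two sets are still disjoint and have a feasible union,
\item $\E[\dim(\spn(B_X\cup B_Y)\cap V_k)]$ has not increased for any $k$, and
\item $I(X;Y)\le qa\big(1+\ln\frac{a+b}a\big)$, where the right side is $0$ if $a=0$.
\end{itemize}
\end{lemma}

The proof has a probabilistic part and an algebraic part. Given a relation $\cR$, call a sequence of pairs $(x_1,y_1),(x_2,y_2),\ldots$ in $\cR$ \emph{triangular} if $(x_i,y_j)\notin\cR$ whenever $i<j$.

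\begin{lemma}\label{lem:recouple}
If every triangular sequence of $\cR$ has length at most $\Delta$, then for every distribution $P$ on $\cR$ there is a distribution on $\cR$ with the same marginals and with mutual information at most $\ln\Delta$.
\end{lemma}
\begin{proof}
Let $(X,Y)\sim P$, and let $p$ be the law of $X$. We may restrict $\cR$ to values of positive marginal probability. Consider the compact convex set of distributions $P'$ on $\cR$ with the correct second marginal. The minimum mutual information that we seek equals
\[
\min_{P'}\ \sup_u\ \Big\{\E\big[\KL(P'(\cdot\mid Y)\,\|\,p)\big]+\sum_xu(x)\big(p(x)-P'(x)\big)\Big\}\enspace,
\]
where $u$ ranges over all real functions. The expression is convex and continuous in $P'$ and linear in $u$, so we may exchange the minimum and the supremum. Put $f=\exp(u)$ and $F(y)=\sum_{x:(x,y)\in\cR}p(x)f(x)$. By Fact~(F4), the inner minimum is then $\E[\ln f(X)]-\E[\ln F(Y)]$. By Jensen's inequality it suffices to show that $\E[f(X)/F(Y)]\le\Delta$.

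Give each pair $(x,y)$ in the support of $P$ an independent exponential clock of rate $P(x,y)f(x)$. Call $(x,y)$ a \emph{record} if its clock is the first to ring among all pairs $(x',y')$ with $(x',y)\in\cR$. These pairs include $(x,y)$ and have total rate $F(y)$. So the expected number of records is $\sum_{x,y}P(x,y)f(x)/F(y)=\E[f(X)/F(Y)]$. Listed in the order in which they ring, the records form a triangular sequence, and thus there are at most $\Delta$ of them.
\end{proof}

\begin{lemma}\label{lem:skew}
Fix a chain and integers $0\le c_1\le\dots\le c_K=\alpha+\beta$. Say that a list $x$ of $\alpha$ vectors is related to a list $y$ of $\beta$ vectors if together they are linearly independent and $\dim(\spn(x,y)\cap V_k)\le c_k$ for all $k$. Then every triangular sequence has length at most $\binom{\alpha+\beta}\alpha$.
\end{lemma}
\begin{proof}
Let $\Pi$ be the vector space of linear maps $\pi\colon V\to\mathbb F^{\alpha+\beta}$ that send each $V_k$ into the span of the first $c_k$ unit vectors. If $(x,y)$ is not related, then its image under every $\pi\in\Pi$ is linearly dependent.

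If $(x,y)$ is related, then its image under some $\pi\in\Pi$ is independent. To see this, choose a basis $v_1,\dots,v_{\alpha+\beta}$ of $\spn(x,y)$ such that each space $\spn(x,y)\cap V_k$ is spanned by a prefix of it. Extend it to a basis of $V$ that contains a basis of every $V_k$. Then map $v_j$ to the $j$-th unit vector, and map the added vectors to $0$.

Now take a finite triangular sequence $(x_i,y_i)$. Each determinant $\det(\pi x_i,\pi y_i)$ is a non-zero polynomial on $\Pi$. Since $\mathbb F$ is infinite, a single $\pi$ makes all of them non-zero. Let $\xi_i$ and $\eta_i$ be the exterior products of the vectors in $\pi x_i$ and in $\pi y_i$. Then $\xi_i\wedge\eta_i\ne0$, while $\xi_i\wedge\eta_j=0$ for $i<j$. Hence the $\xi_i$ are linearly independent in the $\alpha$-th exterior power of $\mathbb F^{\alpha+\beta}$, whose dimension is $\binom{\alpha+\beta}\alpha$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:decouple}]
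Take $\nu$ independent copies of $(X,Y)$, and write $\mathbf X$ and $\mathbf Y$ for the two resulting tuples. Place the points of the $j$-th copy in the $j$-th summand of $V^\nu$, and equip $V^\nu$ with the chain $(V_k^\nu)_k$. Let $\alpha$ and $\beta$ be the numbers of points of $\mathbf X$ and $\mathbf Y$, and let $c_k$ be the dimension of the intersection of their joint span with $V_k^\nu$. The tuple $\tau=(\alpha,\beta,c_1,\dots,c_K)$ takes a number of values that is polynomial in $\nu$, so $H(\tau)=O(\ln\nu)$.

For each value of $\tau$, apply Lemma~\ref{lem:recouple} to the conditional law of $(\mathbf X,\mathbf Y)$, with the relation of Lemma~\ref{lem:skew}. This gives a new pair $(\mathbf X',\mathbf Y')$ with the same marginals. In every coordinate its points are jointly independent, and the intersection of its span with $V_k^\nu$ has dimension at most $c_k$.

Let $\psi(x,y)=x\ln\frac{x+y}x+y\ln\frac{x+y}y$. This function is concave, increasing and homogeneous, and $\ln\binom{\alpha+\beta}\alpha\le\psi(\alpha,\beta)$. Therefore
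\[
I(\mathbf X';\mathbf Y')\le H(\tau)+I(\mathbf X';\mathbf Y'\mid\tau)\le O(\ln\nu)+\psi(\E\alpha,\E\beta)\le O(\ln\nu)+\nu q\,\psi(a,b)\enspace.
\]
The coordinates $X'_j$ are independent, so $\sum_jI(X'_j;Y'_j)\le I(\mathbf X';\mathbf Y')$ by Fact~(F1).

Consider the average of the laws of the $\nu$ pairs $(X'_j,Y'_j)$. It has the right marginals. It satisfies the first two requirements, since dimensions add over direct sums. By Fact~(F3), its mutual information is at most $q\psi(a,b)+O(\ln\nu/\nu)$. Let $\nu\to\infty$ and use compactness. The lemma follows since $\psi(a,b)\le a\ln\frac{a+b}a+a$.
\end{proof}

We included a chain in Lemma~\ref{lem:decouple} in order to control conflicts with other levels. The next lemma supplies the chain.

\begin{lemma}\label{lem:chain}
For every random set $U$ of elements there are a chain and numbers $z_k\ge0$ such that $\sum_kz_k\dim V_k=\E[r(U)]$ and, for every fixed set $B$,
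\[
\E[\kappa(B,U)]\le\varphi(B):=\sum_kz_k\dim(\spn B\cap V_k)\enspace.
\]
\end{lemma}
\begin{proof}
The function $f(V')=\E[\dim(V'\cap\spn U)]$ on subspaces is monotone and takes finitely many values. It is also supermodular: $f(V'+V'')+f(V'\cap V'')\ge f(V')+f(V'')$. Let $V_0=\{0\}$. While $V_{k-1}\ne V$, choose $V_k\supsetneq V_{k-1}$ to maximize
\[
s_k=\frac{f(V_k)-f(V_{k-1})}{\dim V_k-\dim V_{k-1}}\enspace.
\]
Since $V_{k+1}$ was a candidate in step $k$, we have $s_{k+1}\le s_k$. Put $s_{K+1}=0$ and $z_k=s_k-s_{k+1}$. Summation by parts gives $\sum_kz_k\dim V_k=f(V)=\E[r(U)]$.

Let $Y_k=\spn B\cap V_k$. By supermodularity and the choice of $V_k$,
\[
f(Y_k)-f(Y_{k-1})\le f(Y_k+V_{k-1})-f(V_{k-1})\le s_k(\dim Y_k-\dim Y_{k-1})\enspace.
\]
Summing over $k$ gives $\E[\kappa(B,U)]=f(\spn B)\le\varphi(B)$.
\end{proof}

\subsection{Virtual solutions for linear matroids}\label{sec:high}

\begin{proposition}\label{prop:high}
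For every linear matroid $M$ there is a virtual solution with guarantee at least $0.4W_1-0.05\,tW$.
\end{proposition}

The set $K^d_\ell$ is smaller than we need by a factor of $4^d$. We compensate by taking $4^d$ copies of it and decoupling them. This costs about $qd$ nats per element, while each element has a slack of about $2^dL$.

\begin{proof}
We build a random feasible set $B_\ell$ in each level, for $\ell=m,m-1,\dots,1$, independently across levels. Let $k_\ell=\E|B_\ell|$.

\emph{An initial coupling.} Fix $\ell$. For every $d\in\{1,\dots,D\}$ create $4^d$ indices $\lambda$ of \emph{class} $d$. Draw $S_\ell$. Given $S_\ell$, and independently for each $\lambda$ of class $d$, draw $(T_\lambda,K_\lambda)$ from the conditional law of $(T^d_\ell,K^d_\ell)$. Let $B_\lambda$ consist of the elements of $K_\lambda$ that lie in no $K_{\lambda'}$ with an earlier index. Put $X_\lambda=(T_\lambda,B_\lambda)$ and $B_\ell=\bigcup_\lambda B_\lambda\subseteq S_\ell$.

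By Lemma~\ref{lem:sample}(c), the sum $\mu_e=\sum_\lambda\Pr[e\in K_\lambda\mid S_\ell]$ is at most $t$. By inclusion and exclusion, $\Pr[e\in B_\ell\mid S_\ell]$ lies between $\mu_e-\mu_e^2/2\ge0.9\mu_e$ and $\mu_e$. Therefore
\begin{equation}\label{eq:size}
k_\ell\le t\,\E|S_\ell|\qquad\text{and}\qquad\sum_\ell w_\ell k_\ell\ge0.9W_1\enspace.
\end{equation}
Apply Lemma~\ref{lem:chain} to the set $U_\ell=\bigcup_{j>\ell}B_j$, which has already been built. Observation~\ref{obs:thin} shows that the resulting function $\varphi$ satisfies
\begin{equation}\label{eq:phi}
\E[\varphi(B_\ell)]\le t\,\E[r(U_\ell)]\le tq\sum_{j>\ell}k_j\enspace.
\end{equation}

\emph{The final coupling.} Consider all joint laws of the variables $X_\lambda$ of this level that keep each marginal, make the sets $B_\lambda$ disjoint with a feasible union $B_\ell$, and satisfy~\eqref{eq:phi}. They form a non-empty compact set, and we use one of maximum entropy. The bounds~\eqref{eq:size} still hold.

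Let $X_{-\lambda}$ collect the other variables of the level, and let $k_\lambda=\E|B_\lambda|$. Applying Lemma~\ref{lem:decouple} to $X_\lambda$ and $X_{-\lambda}$ produces another law in our set. The joint entropy is $H(X_\lambda)+H(X_{-\lambda})-I(X_\lambda;X_{-\lambda})$, and the lemma preserves the first two terms. So maximality implies
\begin{equation}\label{eq:dec}
I(X_\lambda;X_{-\lambda})\le qk_\lambda\big(1+\ln(k_\ell/k_\lambda)\big)\qquad\text{for every }\lambda\enspace.
\end{equation}

\emph{The virtual solution.} Run the greedy algorithm on the points of $B_m,B_{m-1},\dots,B_1$, in this order, with a fixed order inside each level. Let $G$ be the set of elements all of whose points are accepted. Let $A$ be a uniformly random subset of $G$, and let $A_\lambda=A\cap B_\lambda$. For a part of class $d$ take $\beta_\lambda=8^{-d}$ and $\sigma_\lambda=2^dL-d\ln8$. Condition (ii) holds since $\sum_{d\ge1}4^d8^{-d}=1$. Condition (iii) follows from Lemma~\ref{lem:sample}(b), since $A_\lambda\subseteq B_\lambda$ and the law of $X_\lambda$ has not changed. Note that $\sigma_\lambda-1\ge2^{d-1}L$.

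As $B_\ell$ and $U_\ell$ are independent, $\E|B_\ell\setminus G|\le\E[\kappa(B_\ell,U_\ell)]\le\E[\varphi(B_\ell)]$. Hence, by~\eqref{eq:phi} and~\eqref{eq:size},
\[
\E[w(A)]\ge\frac12\Big(1-\frac{tq}{\Gamma-1}\Big)\sum_\ell w_\ell k_\ell\ge0.4W_1\enspace.
\]

\emph{Leakage.} Fix a part $\lambda$ in level $\ell$, and let $Y$ collect all the variables $X_{\lambda'}$ with $\lambda'\ne\lambda$, from all levels. Then
\[
I(T_\lambda;A\setminus A_\lambda)\le I(X_\lambda;Y)+I(X_\lambda;A\setminus A_\lambda\mid Y)\enspace.
\]
The levels are independent, so the first term is bounded by~\eqref{eq:dec}. For the second term, let $G'$ be the set obtained instead of $G$ when $B_\lambda$ is left out of the greedy run. It is determined by $Y$. By Fact~(F5), we have $G\setminus B_\lambda\subseteq G'$, and $G'$ has at most $q|B_\lambda|$ further elements. So Observation~\ref{obs:mask} bounds the second term by $qk_\lambda$.

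Now sum over the $4^d$ parts of class $d$ in level $\ell$. Their values $k_\lambda$ add up to some $y\le k_\ell$. By concavity, the right sides of~\eqref{eq:dec} add up to at most $qy(1+\ln(4^dk_\ell/y))\le qk_\ell(1+2d)$. Together with~\eqref{eq:size} and Lemma~\ref{lem:sample}(a), the total leakage of these parts is at most $(2d+3)q\cdot t\,\E|S_\ell|$. Consequently,
\[
\sum_\lambda w_{\ell(\lambda)}\frac{\leak_\lambda}{\sigma_\lambda-1}\le tW\sum_{d\ge1}\frac{(2d+3)q}{2^{d-1}L}=\frac{14}{300}\,tW\le0.05\,tW\enspace.\qedhere
\]
\end{proof}

\subsection{Combining the constructions}\label{sec:combine}

\begin{proof}[Proof of Theorem~\ref{thm:construct}]
At least one of $W_0$ and $W_1$ is at least $tW/4$. If $M$ is linear, then Proposition~\ref{prop:low} or Proposition~\ref{prop:high} gives a guarantee of at least $0.1\,tW-0.05\,tW=tW/20$.

Now let $M$ be arbitrary and $\ln n\le q$. The prophet can take the active element of any single agent, so $\sum_ew(e)\rho_e\le nW$. By Lemma~\ref{lem:sample}(b),
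\[
W_1\le t\sum_{d\ge1}\theta_d\sum_ew(e)\rho_e\le2n\exp(-600q)\cdot tW\le tW/4\enspace.
\]
Thus $W_0\ge tW/4$, and Proposition~\ref{prop:low} suffices.
\end{proof}

\section{From Virtual Solutions to Prophet Inequalities}

In this section we prove Theorem~\ref{thm:simulate}, and then derive Theorems~\ref{thm:main} and~\ref{thm:general}.

The algorithm draws the set $A$ one agent at a time. When agent $i$ arrives, let $A_{<i}$ be the restriction of $A$ to the earlier agents, which has already been drawn. For each element $e$ of $i$, let $\pi_e=\Pr[e\in A\mid A_{<i}]$.
\begin{itemize}
\item If $e$ is the active element of $i$, then with probability $\min\{1,\pi_e/\rho_e\}$ the algorithm accepts $e$ and puts it into $A$.
\item In all other cases it rejects $i$. It then puts an element $e$ of $i$ into $A$ with probability proportional to $\pi_e-\min\{\pi_e,\rho_e\}$, or no element with probability proportional to $1-\sum_e\pi_e$.
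\end{itemize}
Overall, $e$ enters $A$ with conditional probability exactly $\pi_e$, so $A$ has the prescribed law. The accepted elements form a subset of $A$, and are therefore feasible. The algorithm uses no knowledge of the future order, and its expected weight is $\sum_ew(e)\,\E[\min\{\pi_e,\rho_e\}]$.

\begin{proof}[Proof of Theorem~\ref{thm:simulate}]
Fix the order. For an element $e$ of agent $i$, let $\pi_{\lambda,e}=\Pr[e\in A_\lambda\mid A_{<i}]$. Conditions (i) and (ii) give $\min\{\pi_e,\rho_e\}\ge\sum_\lambda\min\{\pi_{\lambda,e},\beta_\lambda\rho_e\}$, where the sum is over the parts in the level of $e$. So it suffices to prove, for each part $\lambda$, that
\begin{equation}\label{eq:part}
\sum_e\E[\min\{\pi_{\lambda,e},\beta_\lambda\rho_e\}]\ge\E|A_\lambda|-\frac{\leak_\lambda}{\sigma_\lambda-1}\enspace.
\end{equation}

Write $T=T_\lambda$, $B=A_\lambda$ and $Y=A\setminus A_\lambda$, and drop the index from $\beta$ and $\sigma$. Order the elements of the level by arrival, and let $T_{<e}$ and $B_{<e}$ be the restrictions to the elements before $e$. Define
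\[
a_e=\Pr[e\in B\mid T_{<e},B_{<e},Y]\qquad\text{and}\qquad b_e=\Pr[e\in B\mid T_{<e}]\enspace.
\]
Since $T_{<e}$ is determined by $T\setminus\{e\}$, condition (iii) gives $b_e\le\beta\exp(-\sigma)\rho_e$. Since $A_{<i}$ is determined by $(B_{<e},Y)$, Jensen's inequality gives
\[
\E[\min\{\pi_{\lambda,e},\beta\rho_e\}]\ge\E[\min\{a_e,\beta\rho_e\}]\ge\Pr[e\in B]-\E\big[a_e\one[a_e>\beta\rho_e]\big]\enspace.
\]
The divergence between Bernoulli laws satisfies $\KL(a\|b)\ge\max\{0,a\ln(a/b)-a\}$. Hence
\[
a_e\one[a_e>\beta\rho_e]\le\frac{\KL(a_e\|b_e)}{\sigma-1}\enspace.
\]

It remains to bound the divergences. Let $\chi_e=(\one[e\in T],\one[e\in B])$. By data processing and the chain rule,
\begin{align*}
\sum_e\E[\KL(a_e\|b_e)]&\le\sum_eI(\chi_e;B_{<e},Y\mid T_{<e})=\sum_eH(\chi_e\mid T_{<e})-H(T,B\mid Y)\\
&\le H(T)+\ln2\cdot\E|T|-H(T\mid Y)\le\leak_\lambda\enspace.
\end{align*}
The second inequality holds because $\one[e\in B]$ is a single bit that vanishes unless $e\in T$. This proves~\eqref{eq:part}.
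\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:general}]
A $q$-parity constraint is also a $q'$-parity constraint for every $q'\ge q$. So we may assume that $\ln q\ge100$, and for Theorem~\ref{thm:general} we may replace $q$ by $\lceil p\rceil$. Let $\Gamma=2^g$ be the least power of two that is at least $\ln q$. Then $g=O(\log\log q)$.

Round every positive value down to a power of two, and replace it by $0$ if its exponent lies outside a finite range. By monotone convergence, the range can be chosen so that the prophet keeps a third of its expected value. Split the exponents into residue classes modulo $g$. One class carries at least a $1/g$ fraction of what remains, and we replace all values outside this class by $0$. The result is a $\Gamma$-graded instance in which $W$ is at least $1/(3g)$ times the original optimum.

Theorems~\ref{thm:construct} and~\ref{thm:simulate} now give a ratio of $O(gq/\log q)$. If all non-zero values lie within a constant factor of each other, then only $O(1)$ residue classes occur, and the factor $g$ is not lost.
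\end{proof}

\section{The Almighty Adversary}\label{sec:lower}

In this section we prove Theorem~\ref{thm:almighty}. Let $b=10q$, and let $n_\ell=b^{q-\ell}$ for $\ell=1,\dots,q$. A \emph{slot} is a pair $(j,s)$ with $1\le s\le n_j$. Level $\ell$ has one agent for every tuple $z=(s_1,\dots,s_\ell)$ with $1\le s_j\le n_j$. This agent \emph{uses} the slots $(j,s_j)$ for $j\le\ell$, and its \emph{home} is $(\ell,s_\ell)$. It is active with probability $\rho_\ell=1/(n_1\cdots n_{\ell-1})$. Its value is $w_\ell=1/n_\ell$ if it is active, and $0$ otherwise.

A set is feasible if it uses no slot twice. This is the intersection of $q$ partition matroids, one for each $j$. Note that every slot of level $\ell$ is the home of exactly $1/\rho_\ell$ agents.

\begin{lemma}\label{lem:prophet}
The expected value of the prophet is at least $q/2$.
\end{lemma}
\begin{proof}
In every home pick the first active agent in a fixed order. One exists with probability at least $1-\exp(-1)$. Discard a picked agent of level $\ell$ if its home is used by an active agent of a higher level, or if one of its other slots is used by another active agent of level at least $\ell$. The remaining agents form a feasible set.

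A slot of level $j$ is used by $b^{j-\ell'}$ active agents of level $\ell'\ge j$ in expectation. Conditioning on an agent being picked does not make any other agent more likely to be active. So a picked agent is discarded with probability at most $q/(b-1)\le1/9$. Thus, each level contributes at least $\frac89(1-\exp(-1))>\frac12$.
\end{proof}

For a set $\cL$ of agents, let $a(j,s)$ be the fraction of the agents with home $(j,s)$ that lie in $\cL$. Define
\[
\Phi(\cL)=\sum_{\ell=1}^q\ \sum_{(s_1,\dots,s_\ell)\in\cL}w_\ell\rho_\ell\exp\Big(-\sum_{j<\ell}a(j,s_j)\Big)\enspace.
\]
The next lemma shows that, against the almighty adversary, adaptivity is hardly better than fixing in advance the set $\cL$ of agents that may be accepted.

\begin{lemma}\label{lem:static}
The almighty adversary can hold every online algorithm to an expected value of at most $\max_{\cL}\Phi(\cL)+1/9$.
\end{lemma}
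\begin{proof}
Fix the random bits of the algorithm. At any moment, call an agent that has not arrived \emph{live} if the algorithm would accept it were it to arrive next and be active. The adversary gives every agent a turn, in order of decreasing level. The turn of $z=(s_1,\dots,s_\ell)$ is as follows.
\begin{enumerate}
\item As long as some agent has not arrived and is not live, let it arrive. This gives the algorithm no value.
\item If $z$ has arrived, the turn ends. Otherwise put $z$ into $\cL$, and look at its value. If $z$ is inactive, let it arrive and end the turn.
\item Let $F_z$ be the set of agents that have not arrived and whose home is $(j,s_j)$ for some $j<\ell$. If $F_z$ contains an active agent, let one such agent arrive. Then let $z$ and the rest of $F_z$ arrive.
\end{enumerate}
The adversary looks at a value only in the turn in which that agent arrives. Thus, after step 1, the agents that have not arrived are still independently active with their original probabilities, conditioned on the history.

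From $F_z$ the algorithm gains at most $\sum_{j<\ell}w_j\le w_\ell/(b-1)$, and only if $z$ is active. In expectation, these gains add up to at most $q/(b-1)\le1/9$.

If $F_z$ contains an active agent, then the first agent to arrive in step 3 is live, so it is accepted and blocks $z$. Hence, the conditional probability of gaining $w_\ell$ from $z$ in its turn is at most $\rho_\ell\exp(-\rho(F_z))$, where $\rho(F_z)$ is the sum of the activation probabilities in $F_z$. Agents of lower levels have their turns later. So $F_z$ contains every agent of the final set $\cL$ with home $(j,s_j)$, $j<\ell$, and $\rho(F_z)\ge\sum_{j<\ell}a(j,s_j)$ in every outcome. These gains therefore add up to at most $\E[\Phi(\cL)]$ in expectation.
\end{proof}

\begin{lemma}\label{lem:tower}
$\Phi(\cL)\le9\log^*q+1$ for every set $\cL$.
\end{lemma}
\begin{proof}
Choose $s_1,\dots,s_q$ independently and uniformly. Let $a_j=a(j,s_j)$ and $Y_\ell=\sum_{j<\ell}a_j$. Level $\ell$ has $1/(w_\ell\rho_\ell)$ agents, so
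\[
\Phi(\cL)=\sum_\ell\E\big[\one[(s_1,\dots,s_\ell)\in\cL]\cdot\exp(-Y_\ell)\big]\enspace.
\]
Given $s_\ell$, the indicator has mean $a_\ell$. So the outcomes with $a_\ell\le1/q$ contribute at most $1$ in total. Every other outcome has $a_\ell\in J_k:=(1/p_{k+1},1/p_k]$ for some $0\le k<\log^*q$. We show that each $k$ contributes less than $9$.

Fix $k$, and let $p=p_k$ and $\mu_j=\E[a_j\one[a_j\in J_k]]$. Since $\exp(-x)\le1-x/2$ on $[0,1]$, we have $\E[\exp(-pa_j)]\le\exp(-p\mu_j/2)$. Condition on a value of $s_\ell$ with $a_\ell\in J_k$. Then $a_\ell^{-1/p}\le p_{k+1}^{1/p}=\exp(1)$. By H\"older's inequality and independence, the conditional expectation of the $\ell$-th term is at most
\[
a_\ell^{1-1/p}\,\big(\E[\exp(-pY_\ell)]\big)^{1/p}\le a_\ell\exp\Big(1-\frac12\sum_{j<\ell}\mu_j\Big)\enspace.
\]
As $\mu_\ell\le1$, the total contribution of $k$ is at most
\[
\sum_\ell\mu_\ell\exp\Big(1-\frac12\sum_{j<\ell}\mu_j\Big)\le\exp(3/2)\int_0^\infty\exp(-x/2)\,dx<9\enspace.\qedhere
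\]
\end{proof}

By Lemmata~\ref{lem:static} and~\ref{lem:tower}, every algorithm gets at most $11\log^*q$ in expectation. Together with Lemma~\ref{lem:prophet}, this proves Theorem~\ref{thm:almighty}.

\section{Details on applications}

\begin{proof}[Proof of Corollary~\ref{cor:price}]
Given $A_{<i}$, our algorithm accepts agent $i$ with some probability $p_i$. Offer $i$ a price that it accepts with probability exactly $p_i$, breaking ties at random, and make no offer if $p_i=0$. After a sale, extend $A$ according to its conditional law given that the algorithm accepts $i$. Otherwise, extend it according to its conditional law given that the algorithm rejects $i$. The joint law of $A$ and the set of served agents is unchanged, so feasibility is maintained. Agent $i$ is now served on the top $p_i$ fraction of its values, which can only increase the expected welfare.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:copm}]
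Use the instance of Section~\ref{sec:lower}. A COPM is an online algorithm that faces the almighty adversary, and its revenue is at most its welfare. So both are at most $11\log^*q$ in expectation. Now consider the mechanism that serves a maximum value feasible set among the agents who report being active, and charges $w_\ell$ to each served agent of level $\ell$. It is truthful, and both its revenue and its welfare equal the value of the prophet. By Lemma~\ref{lem:prophet}, this is at least $q/2$ in expectation.
\end{proof}

\appendix
\section{Standard Facts on Entropy and Matroids}\label{app}

We write $H$ for Shannon entropy, $\KL$ for relative entropy, and $I(X;Y\mid Z)=H(X\mid Z)-H(X\mid Y,Z)$. Facts (F1)--(F4) follow from the chain rule and the convexity and non-negativity of relative entropy; see~\cite{CT}.
\begin{enumerate}
\item[(F1)] If $X_1,\dots,X_k$ are independent given $Z$, then $\sum_jI(X_j;Y\mid Z)\le I(X_1,\dots,X_k;Y\mid Z)$.
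\item[(F2)] If $Y_1,\dots,Y_k$ are independent given $(X,Z)$, then $I(X;Y_1,\dots,Y_k\mid Z)\le\sum_jI(X;Y_j\mid Z)$.
\item[(F3)] On joint laws with fixed marginals, $I(X;Y)$ is a convex function.
\item[(F4)] Over distributions $P'$ supported on a set $\Omega$, the minimum of $\KL(P'\|p)-\sum_xP'(x)u(x)$ equals $-\ln\sum_{x\in\Omega}p(x)\exp(u(x))$.
\end{enumerate}
The greedy algorithm scans a list of points, and accepts a point exactly when it is not spanned by the points before it.
\begin{enumerate}
\item[(F5)] If $k$ points are deleted from the list, then every other accepted point is still accepted, and at most $k$ further points become accepted.
\end{enumerate}
The first claim holds because spans only shrink. The second holds because the number of accepted points is the rank of the list, which does not grow.

\end{document}
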